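\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{array}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newdefinition{defi}{Definition}

\begin{document}

\begin{frontmatter}

\title{Meromorphically integrable analytic potentials decaying faster than the inverse square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, the meromorphically integrable real potentials which are analytic at infinity and decay faster than $1/r^2$. No homogeneity, no symmetry and no bound on the degree of the first integrals is assumed. These potentials are exactly those of the form $f(\rho)|\nabla\rho|^2$, where $\rho$ labels a family of confocal ellipsoids. In particular they are all separable, with quadratic first integrals, and the rational ones are central. The proof uses the monodromy of higher variational equations along radial orbits lying at infinity.
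\end{abstract}

\end{frontmatter}

\section{Introduction}

We consider Hamiltonian systems
$$H(q,p)=\tfrac12|p|^2+V(q),\qquad q\in\mathbb{R}^n,\quad n\geq 2,$$
and we ask for which potentials $V$ they are integrable. When the first integrals are quadratic in the momenta, the answer is the classical theory of separation of variables, which in the plane is the Bertrand-Darboux Theorem \cite{Whittaker,Kalnins}. For integrals of higher degree, the direct method treats one degree at a time \cite{Hietarinta,NY}. Morales-Ramis theory \cite{MR,MRS} treats all degrees at once, but it needs an explicit orbit, and so the classifications it has produced mostly concern homogeneous potentials, see for example \cite{MP}.

The closest result to ours is due to Combot \cite{Combot,Combot1}. He proved that a real analytic homogeneous potential in the plane, of negative degree other than $-2$, is meromorphically integrable only if it is invariant by rotation, and he suggested an extension to higher dimension. Here we remove both the restriction on the dimension and the homogeneity, for all degrees $\leq -3$.

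Let us write $r=|q|$, $u=1/r$ and $\theta=q/r\in S^{n-1}$. By a \emph{neighbourhood of infinity} we mean a set $\mathcal{U}=\{|u|<u_0\}\times\mathcal{S}$, where $u\in\mathbb{C}$ and $\mathcal{S}$ is a connected neighbourhood of $S^{n-1}$ in the complex sphere. A real potential is \emph{analytic at infinity} if it extends holomorphically to such a set. It is then the sum of a convergent series $\sum_j r^{-j}U_j(\theta)$ with real analytic coefficients.

\begin{defi}
A potential analytic at infinity is \emph{meromorphically integrable} if it has $n$ functionally independent first integrals in involution which are meromorphic on $\mathbb{C}^n\times\mathcal{U}$, for some neighbourhood of infinity $\mathcal{U}$. It is \emph{polynomially integrable} if it has $n$ such integrals which are polynomial in $p$, with smooth coefficients on some real domain $\{r>R\}$.
\end{defi}

The first notion includes meromorphy along $u=0$. The second requires nothing at infinity.

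Given a real symmetric matrix $A$ of trace zero, we define $\rho=\rho_A(q)$ for large $r$ by
\begin{equation}\label{rho}
\langle(\rho^2+A)^{-1}q,q\rangle=1,\qquad \rho\sim r .
\end{equation}
The level sets of $\rho$ are confocal ellipsoids, and $\rho=r$ if $A=0$. Our main results are the following.

\begin{thm}\label{main}
Let $V$ be analytic at infinity, in dimension $n\geq2$, with $V=O(r^{-3})$. The following properties are equivalent.
\begin{enumerate}
\item[(i)] $V$ is meromorphically integrable.
\item[(ii)] $V$ is polynomially integrable.
\item[(iii)] After a translation, we have
$$V=f(\rho_A)\,|\nabla\rho_A|^2$$
for a real symmetric matrix $A$ of trace zero and a real convergent series $f(\rho)=\sum_{j\geq3}c_j\rho^{-j}$.
\end{enumerate}
In this case $V$ has $n$ independent quadratic first integrals in involution.
\end{thm}

\begin{thm}\label{homog}
Let $V$ be real analytic on $\mathbb{R}^n\setminus\{0\}$ and homogeneous of integer degree $-k\leq-3$. If $V$ has $n$ independent first integrals in involution, meromorphic on $\mathbb{C}^n\times\{u\neq0\}\times\mathcal{S}$, then $V=c\,r^{-k}$.
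\end{thm}

\begin{cor}\label{rational}
Let $V=N/D$, where $N,D$ are real polynomials, $\deg D\geq\deg N+3$, and the leading form of $D$ does not vanish on $S^{n-1}$. Then $V$ is meromorphically or polynomially integrable if and only if it is invariant by the rotations around some point.
\end{cor}

For $n=2$, Theorem \ref{homog} is Combot's result, and our proof of it follows his. The Corollary applies for instance to any finite sum of terms $c\,|q-a|^{-2m}$ with $m\geq2$, such as a cluster of Lennard-Jones centres. Such a sum is integrable only if it has a single centre.

It is classical to apply non-integrability criteria to the dominant homogeneous part of a potential \cite{Yoshida,CMP}. This constrains the first term of the series. The point of Theorem \ref{main} is to control all the following terms, each of which is an arbitrary analytic function on the sphere. We obtain from them linear conditions of Melnikov type on commutators of loops. The use of monodromy commutators comes from \cite{Combot}, and so does the strategy of proving uniqueness and then comparing with a known integrable family. For the relation between Melnikov integrals and Galois groups, see \cite{Morales}.

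The article is organized as follows.
\begin{itemize}
\item We first apply the Morales-Ramis-Sim\'o Theorem to radial orbits at infinity.
\item We then study the potentials of (iii), and deduce the Corollary from Theorem \ref{main}.
\item We prove that the first term of an integrable potential is central, which gives Theorem \ref{homog}.
\item We finally prove Theorem \ref{main} by induction on the terms of the series. For $V\sim r^{-3}$, one term escapes the linear conditions and needs a computation at third order.
\end{itemize}

\section{Morales-Ramis-Sim\'o Theorem and orbits at infinity}

\subsection{The Morales-Ramis-Sim\'o Theorem}

We use two known results.

\begin{thm}[Morales-Ramis-Sim\'o \cite{MRS}]\label{mrs}
Let $\Gamma$ be a connected non-stationary integral curve of a holomorphic Hamiltonian system. Assume the system is Liouville integrable, with first integrals meromorphic near $\Gamma$. Then, for every $N$, the Galois group of the $N$-th variational equation over the field of meromorphic functions on $\Gamma$ has an Abelian identity component.
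\end{thm}

\begin{thm}[Morales-Ramis \cite{MR}]\label{table}
Let $k\geq3$ be an integer. Consider the equation $\ddot y=-\lambda\phi^{k-2}y$ along a phase curve of non-zero energy of $\ddot\phi=-\phi^{k-1}$. If its monodromy group is virtually Abelian, then $\lambda$ belongs to the Morales-Ramis table of degree $k$. All entries of this table are non-negative rational numbers.
\end{thm}

\subsection{Radial orbits at infinity}\label{orbits}

Let $V=\sum_{j\geq k}u^jU_j(\theta)$, with $k\geq3$ and $U_k\neq0$. Let $\theta_0$ be a point of $S^{n-1}$ where $|U_k|$ is maximal. Multiplying $V$ by a constant does not affect integrability, so we assume
$$U_k\leq U_k(\theta_0)=1 .$$
We introduce the family
$$V_\epsilon(q)=\epsilon^{-k}V(q/\epsilon)=\sum_{j\geq k}\epsilon^{j-k}u^jU_j(\theta),\qquad
H_\epsilon=\tfrac12w^2+\tfrac12u^2|\eta|^2+V_\epsilon ,$$
where $w$ is the radial momentum and $(\theta,\eta)\in T^*S^{n-1}$. We use the time $\tau$ defined by $d\tau=u^2dt$, for which $du/d\tau=-w$.

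Fix an energy $E\neq0$. The system $H_0$ has the radial orbit $\theta=\theta_0$, $\eta=0$, which lies on the affine curve
$$C:\quad w^2=2E-2u^k .$$
The forms $u^id\tau=-u^idu/w$ are holomorphic on $C$. It is classical that
\begin{equation}\label{basis}
\text{the classes of } d\tau,\ u\,d\tau,\dots,\ u^{k-2}d\tau\ \text{ form a basis of } H^1(C,\mathbb{C}).
\end{equation}
We remove from the $u$-plane a closed half-line starting at $0$ and avoiding the branch points. We denote by $\Gamma$ the part of $C$ lying over what remains. The inclusion $\Gamma\subset C$ is a homotopy equivalence, and $\log u$ is single-valued on $\Gamma$.

\begin{lem}\label{scaling}
Assume that $V$ satisfies (i), (ii) or the hypothesis of Theorem \ref{homog}. Consider $H_{s^2}$ as a Hamiltonian with $n+1$ degrees of freedom, $s$ being an additional position. Then it is Liouville integrable, with integrals meromorphic near the orbit $\Gamma\times\{s=p_s=0\}$.
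\end{lem}

\begin{proof}
Let $F_1,\dots,F_n$ be the integrals of $H$. For a homogeneous potential, $H_{s^2}=H$ and we take $s,F_1,\dots,F_n$. In general $H_{s^2}(q,p)=s^{-2k}H(q/s^2,s^kp)$, and the scaling multiplies the symplectic form by a constant. So $s$ and the $F_i(q/s^2,s^kp)$ are independent commuting integrals. In case (i) they are meromorphic near the orbit.

In case (ii), let $\mathcal{A}$ be the algebra generated by $r$, $\log r$ and the functions analytic at infinity. It is stable by differentiation. Integrating along rays, we also see that a smooth function whose first derivatives are in $\mathcal{A}$ is in $\mathcal{A}$.

Let $F^{(m)}$ be the part of degree $m$ in $p$ of an integral $F$. We have
$$p\cdot\partial_qF^{(m)}=\nabla V\cdot\partial_pF^{(m+2)} .$$
A Euclidean Killing tensor of rank $m$ has coefficients of degree at most $m$. Hence the derivatives of order $m+1$ of the coefficients of $F^{(m)}$ are constant linear combinations of the derivatives of order $m$ of the coefficients of $p\cdot\partial_qF^{(m)}$. By decreasing induction on $m$, all coefficients of $F$ are in $\mathcal{A}$.

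The substitution $\log r\mapsto\log r+c$ is an automorphism of $\mathcal{A}$ commuting with derivations. So it preserves first integrals, involution and independence. We apply it with $c=\log s^2$ before scaling. The integrals obtained are polynomials in $\log r$ with coefficients meromorphic near the orbit, and so they are meromorphic there.
\end{proof}

\subsection{Holonomy}

On the level $H_\epsilon=E$, and away from $w=0$, we solve for $w$ and take $u$ as the time. This gives a Hamiltonian system on $T^*S^{n-1}$, with Hamiltonian
$$w/u^2=u^{-2}\sqrt{2E-u^2|\eta|^2-2V_\epsilon}\ .$$
Following its solutions along a loop $\delta$ of $\Gamma$ avoiding $w=0$, we obtain a symplectic map $\Phi_\delta$, the \emph{holonomy}. It is defined near $(\theta_0,0)$ and depends holomorphically on $\epsilon$. In the sequel, a \emph{commutator} is a loop $\delta=\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$.

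\begin{prop}\label{commute}
Under the hypotheses of Lemma \ref{scaling}, the Hessian of $U_k$ vanishes at $\theta_0$, and $\Phi_\delta$ is the identity for every commutator $\delta$ and all small $\epsilon$.
\end{prop}

\begin{proof}
We apply Theorem \ref{mrs} to the system of Lemma \ref{scaling}. Let $\kappa\leq0$ be an eigenvalue of the Hessian of $U_k$ at $\theta_0$. Along the orbit, the first variational equation contains
$$y_{\tau\tau}=-\kappa u^{k-2}y,\qquad\text{where } u_{\tau\tau}=-ku^{k-1}.$$
This equation is regular on $C$, so it has the same monodromy on $C$ and on $\Gamma$. After rescaling $u$, it is the equation of Theorem \ref{table} with $\lambda=\kappa/k$. Thus $\kappa=0$.

The normal variations now satisfy $y_{\tau\tau}=0$. The variations of the energy and of $s$ are constant, and the remaining ones are given by quadratures. So the monodromy of the first variational equation is unipotent.

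The monodromy of the $N$-th variational equation consists of the $N$-jets of the flow along loops, and is therefore unipotent too. A unipotent element of a complex algebraic group lies in its identity component. Hence these jets commute for every $N$, and so do the germs themselves. The holonomies are the maps induced by these germs on a transversal to the flow, so they commute.
\end{proof}

For a perturbation $W$ of the potential, we define the Melnikov function
$$\mathcal{M}_\delta(W)=\oint_\delta u^{-2}W\,d\tau .$$
It is computed along the unperturbed solutions, and is a function of their initial condition.

\begin{lem}\label{melnikov}
Consider two systems as above, depending on a parameter $\nu$, whose potentials differ by $\nu^mW+O(\nu^{m+1})$ with $m\geq1$. If both holonomies along $\delta$ are the identity, then $\mathcal{M}_\delta(W)$ is constant.
\end{lem}

\begin{proof}
The two Hamiltonians $w/u^2$ differ by $-\nu^mW/(u^2w)+O(\nu^{m+1})$. By variation of constants, the holonomies differ at order $\nu^m$ by the Hamiltonian vector field of $\mathcal{M}_\delta(W)$.
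\end{proof}

A holomorphic $1$-form $\omega$ on $\Gamma$ has zero integral along a commutator $\delta=\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$. Cutting $\delta$ into its four pieces, we also get
\begin{equation}\label{det}
\oint_\delta\tau\,\omega=\pm\left(\oint_{\gamma_1}d\tau\oint_{\gamma_2}\omega-\oint_{\gamma_2}d\tau\oint_{\gamma_1}\omega\right),
\end{equation}
which is the determinant used in \cite{Combot}. It vanishes for all commutators only if the class of $\omega$ is a multiple of the class of $d\tau$.

\section{The separable potentials}

\subsection{Integrability}

The implicit function theorem shows that $\rho/r$ is analytic at infinity, with
$$\rho^2=r^2-\langle A\theta,\theta\rangle+O(u^2).$$
It follows that
\begin{equation}\label{expansion}
\rho^{-j}|\nabla\rho|^2=u^j+\tfrac{j+2}{2}\langle A\theta,\theta\rangle\,u^{j+2}+O(u^{j+4}).
\end{equation}

Let us recall why (iii) implies (i) and (ii). Put $\langle x,y\rangle_t=\langle(t+A)^{-1}x,y\rangle$ and
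$$G_t=\bigl(1-\langle q,q\rangle_t\bigr)\left(\langle p,p\rangle_t+\frac{2V}{t-\rho^2}\right)+\langle q,p\rangle_t^2 .$$
Assume first that $A$ has simple eigenvalues. The roots $\lambda_1=\rho^2,\lambda_2,\dots,\lambda_n$ of $\langle q,q\rangle_t=1$ are Jacobi's elliptic coordinates \cite{Moser}. With $p_i$ conjugate to $\lambda_i$, we have
$$G_t=\bigl(1-\langle q,q\rangle_t\bigr)\sum_{i=1}^n\frac{|\nabla\lambda_i|^2\,(p_i^2+2F_i)}{t-\lambda_i},\qquad F_1=\frac{f(\rho)}{4\lambda_1},\quad F_i=0\ \ (i>1).$$
This is a St\"ackel system. So the $G_t$ are in involution, and $tG_t\to2H$ as $t\to\infty$. By continuity, the $G_t$ are commuting integrals for every $A$.

Their residues in $t$ give one quadratic integral for each eigenspace of $A$. In an eigenspace of dimension $m$, we add the $m-1$ squared angular momenta of a flag of subspaces of dimensions $2,\dots,m$. We obtain $n$ independent commuting quadratic integrals, whose coefficients are meromorphic at infinity.

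\subsection{Theorem \ref{main} implies Corollary \ref{rational}}

\begin{proof}
The potential $N/D$ is analytic at infinity and is $O(r^{-3})$. Central potentials are integrable. Conversely, assume that $V\neq0$ has the form (iii) with $A\neq0$.

We restrict $V$ to a plane spanned by two eigenvectors of $A$ with distinct eigenvalues. In the elliptic coordinates $\lambda,\mu$ of this plane, $V=g(\lambda)/(\lambda-\mu)$ with $g\neq0$. The function $V$ is rational, and even in both Cartesian coordinates. Their squares are symmetric polynomials in $\lambda,\mu$, so $V$ is a symmetric rational function of $\lambda,\mu$. This gives $g(\lambda)=-g(\mu)$, and so $g=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{homog}}

Theorem \ref{homog} is a particular case of the following statement.

\begin{prop}\label{leading}
Under the hypotheses of Lemma \ref{scaling}, we have $U_k=1$.
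\end{prop}

\begin{proof}
Assume that $U_k$ is not constant, and take normal coordinates $y$ at $\theta_0$. By analyticity and Proposition \ref{commute},
$$U_k=1+W_m(y)+O(|y|^{m+1}),$$
where $W_m\neq0$ is a form of degree $m\geq3$.

We take $\epsilon=0$ and compare the potentials $u^kU_k$ and $u^k$. Both have trivial holonomy along commutators, by Proposition \ref{commute}. We rescale $(y,\eta)\mapsto\nu(y,\eta)$, which divides the Hamiltonians by $\nu^2$. The perturbation becomes $\nu^{m-2}u^kW_m+\dots$, and the solutions for $\nu=0$ are $y+\tau\eta$. As in Lemma \ref{melnikov},
$$\oint_\delta u^{k-2}W_m(y+\tau\eta)\,d\tau$$
is then independent of $(y,\eta)$. Its part linear in $\eta$ is $\langle\nabla W_m(y),\eta\rangle\oint_\delta\tau\,u^{k-2}d\tau$. By \eqref{basis} and \eqref{det}, this is non-zero for some commutator $\delta$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

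It remains to prove that each of (i) and (ii) implies (iii). We may assume $V\neq0$, and then $U_k=1$ by Proposition \ref{leading}. Every point of the sphere can now be taken as $\theta_0$. So, for every $E\neq0$ and every commutator $\delta$, the holonomy $\Phi_\delta$ is the identity near the whole real zero section of $T^*S^{n-1}$.

\subsection{Lemmas about monodromy}

For $\epsilon=0$, the point $\theta$ moves on a great circle. Let $\varphi$ be the angle on this circle and $L$ the angular momentum. We have
$$\varphi_\tau=L,\qquad u_\tau^2=2E-L^2u^2-2u^k .$$
For an integer $l\geq1$ and a polynomial $Y(u)$, we put $\mathcal{L}_lY=Y_{\tau\tau}+l^2L^2Y$. Explicitly,
\begin{equation}\label{L}
\mathcal{L}_lu^m=-m(2m-2+k)u^{m+k-2}+(l^2-m^2)L^2u^m+2m(m-1)Eu^{m-2}.
\end{equation}
The form
$$e^{il\varphi}\,\mathcal{L}_lY\,d\tau=d\bigl(e^{il\varphi}(Y_\tau-ilLY)\bigr)$$
is exact. As $\varphi$ returns to its initial value along a commutator, the integral of this form along a commutator is zero.

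By \eqref{L}, we can reduce any polynomial $S(u)$ by decreasing degrees, and write
\begin{equation}\label{reduction}
S=\mathcal{L}_lY+\sum_{i=1}^{k-2}R_i\,u^i .
\end{equation}
If the coefficients of $S$ are polynomials in $E$ and $L$, then so are the $R_i$. When all $R_i$ vanish identically, we say that $S$ is \emph{$l$-exact}.

\begin{lem}\label{periods}
Assume that $\oint_\delta S(u)e^{il\varphi}d\tau=0$ for every $E\neq0$, every commutator $\delta$ and all small $L$. Then $S$ is $l$-exact.
\end{lem}

\begin{proof}
We may replace $S$ by $\sum R_iu^i$. Assume this is not zero for some $E$, and let $L^aR(u)$ be its term of lowest order in $L$. Take the initial value $\varphi=0$. As $\oint_\delta u^id\tau=0$ for all small $L$, we have
$$\oint_\delta u^ie^{il\varphi}d\tau=ilL\left(\oint_\delta\tau\,u^id\tau\right)_{L=0}+O(L^2).$$
Hence $\oint_\delta\tau R\,d\tau=0$ on $\Gamma$ for all commutators. By \eqref{det}, the class of $R\,d\tau$ is a multiple of the class of $d\tau$. As $R$ is a non-zero combination of $u,\dots,u^{k-2}$, this contradicts \eqref{basis}.
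\end{proof}

We now find the exact monomials.

\begin{lem}\label{monomials}
Let $M\geq k-1$ and $l\geq1$ be integers. If $u^M$ is $l$-exact, then
$$(M,l)=(k-1,1),\qquad (M,l)=(k,2),\qquad\text{or}\qquad k=3,\ (M,l)=(3,1).$$
\end{lem}

\begin{proof}
We take $2E=L^2$ and put $\beta=2/L^2$. Then $L^{-2}\mathcal{L}_l=\mathcal{D}_0+\beta\mathcal{D}_1$, where
$$\mathcal{D}_0u^m=(l^2-m^2)u^m+m(m-1)u^{m-2},\qquad \mathcal{D}_1u^m=-m\left(m-1+\tfrac k2\right)u^{m+k-2}.$$
The reduction \eqref{reduction} gives a solution of $(\mathcal{D}_0+\beta\mathcal{D}_1)Y=u^M$ of the form $Y=\sum_{i=1}^d\beta^{-i}Y_i(u)$, with $Y_d\neq0$. Thus
$$\mathcal{D}_1Y_1=u^M,\qquad \mathcal{D}_0Y_i+\mathcal{D}_1Y_{i+1}=0\quad(i<d),\qquad \mathcal{D}_0Y_d=0 .$$
The first equation shows that $Y_1$ is the sum of a constant and of a non-zero multiple of $u^m$, with $m=M-k+2$. The last one is Chebyshev's equation, so $Y_d=cT_l$ with $c\neq0$.

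Let us bound $d$. For small real $\beta$, the equation $u_\varphi^2=1-u^2-\beta u^k$ has a periodic solution close to $\cos\varphi$, of period $\Theta(\beta)$. Along it, the function $Z=\beta^dY(u(\varphi))$ has period $\Theta(\beta)$ and satisfies
$$Z_{\varphi\varphi}+l^2Z=\beta^du^M,\qquad Z=c\cos l\varphi+O(\beta).$$
Taking the $l$-th Fourier coefficient, we obtain $\Theta(\beta)=2\pi+O(\beta^d)$. On the other hand, integrating around $[-1,1]$,
$$\Theta(\beta)=\oint\frac{du}{\sqrt{1-u^2-\beta u^k}}=\sum_{i\geq0}\binom{2i}{i}\frac{\beta^i}{4^i}\oint\frac{u^{ki}\,du}{(1-u^2)^{i+1/2}} .$$
Computing the residue at infinity, we see that the last integral is non-zero whenever $ki$ is even. So the coefficient of $\beta^2$ is non-zero, and $d\leq2$.

If $d=1$, then $T_l$ is a monomial up to an additive constant. So $m=l\leq2$, which gives the first two cases.

If $d=2$, then $\mathcal{D}_0Y_1=-c\,\mathcal{D}_1T_l$. Comparing degrees gives $m=l+k-2$. If $m=2$, we get the third case. If $m\geq3$, the left side has exactly two non-constant terms, while the right side has $\lceil l/2\rceil$. So $l=3$ or $l=4$. Comparing the ratios of the two coefficients gives respectively
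$$\frac{k(k+1)}{(k-2)(k+4)}=\frac{k}{4(k+4)},\qquad \frac{(k+1)(k+2)}{(k-2)(k+6)}=\frac{k+2}{2(k+6)} .$$
Both are impossible for $k\geq3$.
\end{proof}

On the phase space of a great circle, $\mathcal{M}_\delta(u^jW)$ is a function of $L$ and of the initial angle. We can expand it as a Fourier series in this angle.

\begin{lem}\label{harmonics}
Let $j>k$, $l\geq1$, and let $W$ be real analytic on $S^{n-1}$. Assume that the $l$-th Fourier coefficient of $\mathcal{M}_\delta(u^jW)$ vanishes for all $E\neq0$, all commutators and all great circles. Then $W$ has no spherical harmonic of degree $l$, except possibly when
$$(j,l)=(k+1,1),\qquad (j,l)=(k+2,2),\qquad\text{or}\qquad k=3,\ (j,l)=(5,1).$$
\end{lem}

\begin{proof}
This coefficient is the product of the $l$-th Fourier coefficient of $W$ on the circle and of $\oint_\delta u^{j-2}e^{il\varphi}d\tau$. Outside the listed cases, Lemmas \ref{periods} and \ref{monomials} show that the $l$-th Fourier coefficient of $W$ vanishes on every great circle.

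The continuous functions with this property form a closed subspace invariant by rotation. So this subspace contains the harmonic component $W_l$ of $W$. On the circle spanned by an orthonormal pair $e_1,e_2$, the $l$-th coefficient of $W_l$ is $2^{-l}W_l(e_1-ie_2)$. Thus the harmonic polynomial $W_l$ vanishes on the isotropic cone, and is zero.
\end{proof}

\subsection{The rigidity result}\label{rigidity}

Let $V'$ be a potential of the form (iii), and assume that
$$V-V'=u^jW(\theta)+O(u^{j+1}),\qquad j>k .$$
Proposition \ref{commute} applies to $V$ and to $V'$. By Lemma \ref{melnikov} with $\nu=\epsilon$, the function $\mathcal{M}_\delta(u^jW)$ is constant for every commutator. So Lemma \ref{harmonics} applies to $W$ for all $l\geq1$. We now proceed by induction on $j$.

For $j=k+1$, we take $V'=u^k$ and find that $U_{k+1}$ is an affine function of $\theta$. As
$$|q+a|^{-k}=u^k-k\langle a,\theta\rangle u^{k+1}+O(u^{k+2}),$$
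a translation makes $U_{k+1}$ equal to a constant $c_{k+1}$. Translations preserve (i) and (ii).

For $j=k+2$, we take $V'=u^k+c_{k+1}u^{k+1}$ and find
\begin{equation}\label{second}
U_{k+2}=c_{k+2}+\langle b,\theta\rangle+\langle B\theta,\theta\rangle ,
\end{equation}
where $B$ is symmetric of trace zero, and $b=0$ if $k\geq4$. We prove in Section \ref{three} that $b=0$ also for $k=3$. We put $A=2B/(k+2)$. By \eqref{expansion}, $V$ agrees with a potential $f(\rho_A)|\nabla\rho_A|^2$ up to order $u^{k+2}$.

For $j>k+2$, Lemma \ref{harmonics} shows that $W$ is a constant $c_j$. Adding $c_j\rho^{-j}$ to $f$, we gain one order.

Thus $V=f(\rho_A)|\nabla\rho_A|^2$ as series in $u$, for some real formal series $f$. On an eigenline of $A$ with eigenvalue $a$, we have $\rho^2=r^2-a$ and $|\nabla\rho|^2=r^2/\rho^2$. So $f(\rho)=\rho^2V/r^2$ on this line, and $f$ converges. This proves (iii).

\subsection{The case $k=3$}\label{three}

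The following Lemma completes the proof of Theorem \ref{main}.

\begin{lem}
If $k=3$ and $U_4$ is constant, then $b=0$ in \eqref{second}.
\end{lem}

\begin{proof}
We assume $b\neq0$. We first isolate a planar problem, and then show that it has an obstruction at order $\epsilon^6$.

\medskip\noindent
\emph{Step 1: a bound on the degrees.} Let $\delta$ be a commutator. We compute the operator $\Phi_\delta^*$ by successive approximations. Its coefficient of $\epsilon^a$ is a sum of $O(n)$-equivariant expressions which are multilinear in $U_{3+a_1},\dots,U_{3+a_m}$, with $a_i\geq1$ and $a_1+\dots+a_m=a$. The term with $m=1$ is, up to sign, the Poisson bracket with $\mathcal{M}_\delta(u^{3+a}U_{3+a})$. For $a\geq1$ this sum is zero.

Given an oriented plane, we say that a function or an operator has \emph{charge} $l$ if the rotation of angle $\varphi$ in this plane multiplies it by $e^{il\varphi}$. Charges add in multilinear equivariant expressions. We put
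$$d(a)=\lfloor a/2\rfloor\quad\text{if }B=0,\qquad d(a)=2\lfloor a/2\rfloor\quad\text{if }B\neq0,$$
so that $d(a)+d(a')\leq d(a+a')$.

We claim that $U_{3+a}$ is a polynomial in $\theta$ of degree at most $d(a)$. This holds for $a=1,2$. For $a\geq3$, the terms with $m\geq2$ have by induction no charge greater than $d(a)$, whatever the plane. So the same holds for $\mathcal{M}_\delta(u^{3+a}U_{3+a})$, and the claim follows from Lemma \ref{harmonics}.

\medskip\noindent
\emph{Step 2: reduction to a plane.} We choose orthonormal coordinates such that $e=e_1+ie_2$ satisfies $\langle b,e\rangle\neq0$, and also $\langle Be,e\rangle\neq0$ if $B\neq0$. This is possible because the isotropic cone is irreducible for $n\geq3$, and it is automatic for $n=2$. Put $z=\theta_1+i\theta_2$. In a polynomial of degree at most $d$, the part of charge $d$ is a multiple of $z^d$. The part of charge $d-1$ is the product of $z^{d-1}$ and of an affine function of $\theta_3,\dots,\theta_n$.

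If $B=0$, we look at the part of charge $a/2$ of the coefficient of $\epsilon^a$, for even $a$. It only involves even $a_i$, and only the part of top charge of each $U_{3+a_i}$. So the complex potential
$$\tilde V=u^3+\epsilon^2v_1zu^5+\epsilon^4v_2z^2u^7+\epsilon^6v_3z^3u^9,\qquad v_1\neq0,$$
made of these parts has trivial holonomy along commutators, up to order $\epsilon^6$.

If $B\neq0$, we look at the parts of charges $a$ and $a-1$, for even $a$. Again only even $a_i$ occur. The part of charge $a-1$ is linear in the parts of charge $a_i-1$ of the $U_{3+a_i}$. We keep only what is invariant under $(\theta_3,\dots,\theta_n)\mapsto-(\theta_3,\dots,\theta_n)$. It follows that
$$\tilde V=u^3+\sum_{m=1}^3\epsilon^{2m}\bigl(\alpha_mz^{2m}+\nu v_mz^{2m-1}\bigr)u^{3+2m},\qquad \alpha_1v_1\neq0,$$
has trivial holonomy along commutators, up to order $\epsilon^6$ and to first order in $\nu$.

In both cases the plane $(e_1,e_2)$ is invariant for $\tilde V$, and we restrict to it. There $z=e^{i\varphi}$. Rescaling $z$ and $\nu$, we may assume $v_1=-5$ and $\alpha_1=-5/2$.

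\medskip\noindent
\emph{Step 3: an approximate first integral.} Put $K=iL$. On the energy level we have $w^2=2E+K^2u^2-2\tilde V$ and
$$u_\tau=-w,\qquad z_\tau=Kz,\qquad K_\tau=u^{-2}z\tilde V_z,\qquad w_\tau=\tilde V_u-K^2u .$$
We build a function $J=K^2/2+\dots$ whose derivative vanishes to high order. At the order of a term $c\,z^lu^j$ of $\tilde V$, the function $J$ has a term $z^l(P+wQ)$, where $P,Q$ are polynomials in $u,K,E$.

The unperturbed derivative of this term is
$$z^l\Bigl[lKP-(2E+K^2u^2-2u^3)Q_u+(3u^2-K^2u)Q+w(lKQ-P_u)\Bigr].$$
A perturbation $c\,z^{l'}u^j$ adds to it $z^{l+l'}(T+wR)$, where
\begin{equation}\label{rule}
T=c\bigl(l'u^{j-2}P_K+u^{j-1}(2uQ_u+jQ)\bigr),\qquad R=c\,l'u^{j-2}Q_K .
\end{equation}
Substitution shows that the following terms cancel $dJ/d\tau$ at their respective orders.

For $B=0$:
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|l}
\text{order}&\text{term of }\tilde V&\text{term of }J\\\hline
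\epsilon^2&-5zu^5&P=\frac12K^2u^2+\frac12K^4u+2E,\quad Q=Ku+\frac12K^3\\\hline
\epsilon^4&\frac{21}4z^2u^7&P=-u^5-\frac18K^2u^4+\frac72K^4u^3+\frac74K^6u^2\\
&&\qquad+\,14EK^2u+\frac74EK^4\\
&&Q=\frac72Ku^3+\frac{21}4K^3u^2+\frac74K^5u+7EK
\end{array}$$

For $B\neq0$:
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|l}
\text{order}&\text{term of }\tilde V&\text{term of }J\\\hline
\epsilon^2&-\frac52z^2u^5&P=K^2u^2+E,\quad Q=Ku\\\hline
\nu\epsilon^2&-5zu^5&P=\frac12K^2u^2+\frac12K^4u+2E,\quad Q=Ku+\frac12K^3\\\hline
\epsilon^4&\frac{63}8z^4u^7&P=-u^5,\quad Q=0\\\hline
\nu\epsilon^4&22z^3u^7&P=-2u^5-\frac54K^2u^4+\frac{10}3K^4u^3+5EK^2u\\
&&Q=\frac56Ku^3+\frac{10}3K^3u^2+\frac53EK
\end{array}$$

Suppose that $dJ/d\tau$ vanishes below a given order, and equals $z^l(T+wR)$ at this order. As the holonomy is trivial, the integral of this expression along commutators is zero. We integrate by parts and apply Lemma \ref{periods}. This shows that
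$$S=T+lK\int_0^uR\,du$$
is $l$-exact.

In particular, the coefficients of $\tilde V$ at order $\epsilon^4$ are those of the tables. Indeed, any other value would leave a non-zero multiple of $Ku^5$ as $S$, and $u^5$ is never $l$-exact by Lemma \ref{monomials}.

\medskip\noindent
\emph{Step 4: the obstruction.} We write $\equiv$ for equality modulo the image of $\mathcal{L}_l$, given by \eqref{L} with $L^2=-K^2$. Below, $\sigma$ is a complex constant depending on $v_3$.

If $B=0$, we look at order $\epsilon^6$, where $l=3$. Formula \eqref{rule} gives
$$S/K=\sigma u^7-\tfrac{2387}{8}K^2u^6-140K^4u^5-\tfrac{1365}{4}Eu^4-35EK^2u^3 .$$
We have
\begin{gather*}
u^3\equiv\tfrac43K^4u,\qquad u^4\equiv\tfrac47Eu,\qquad u^5\equiv-\tfrac53EK^2u,\qquad u^6\equiv\tfrac{16}{33}EK^4u,\\
13u^7\equiv\left(\tfrac{24}{11}EK^6+\tfrac{40}{7}E^2\right)u .
\end{gather*}
Therefore
$$S/K\equiv\left[\left(\tfrac{24}{11}\cdot\tfrac{\sigma}{13}+42\right)EK^6+\left(\tfrac{40}{7}\cdot\tfrac{\sigma}{13}-195\right)E^2\right]u .$$
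The first coefficient vanishes only for a negative $\sigma$, and the second only for a positive one. So $S$ is not $3$-exact.

If $B\neq0$, we look at order $\nu\epsilon^6$, where $l=5$. Formula \eqref{rule} gives
$$S/K=\sigma u^7-\tfrac{2563}{48}K^2u^6-\tfrac{325}{4}Eu^4 .$$
We have
$$78u^7\equiv11K^2u^6+60Eu^4,\qquad u^6\equiv\tfrac{672}{55}EK^4u,\qquad u^4\equiv\left(\tfrac47E-\tfrac{64}{5}K^6\right)u .$$
So $K^2u^6$ and $Eu^4$ are linearly independent over $\mathbb{C}$ modulo the image of $\mathcal{L}_5$. If $S$ were $5$-exact, then $\sigma/78$ would be equal both to $233/48$ and to $65/48$.

In both cases we have a contradiction, and so $b=0$.
\end{proof}

\section{Conclusion}

Among the potentials analytic at infinity which decay faster than $1/r^2$, integrability is equivalent to separation of variables. An integrable potential of this class is determined by a family of confocal ellipsoids and by its values on one axis.

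We have not treated potentials which decay like $1/r$ or $1/r^2$, and the statement of Theorem \ref{main} does not extend to them. Euler's problem of two centres with unequal masses and the planar potentials $U(\theta)/r^2$ are integrable, and in general they are not of the form (iii). The method also stops there. For $k=1,2$ the curve $C$ has an Abelian fundamental group, so commutators give no condition. A classification in these two cases would need loops which do not stay near infinity.

\end{document}
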